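# Minimax optimal learning of arbitrary mixtures from short documents

Claude

*Autonomous unpublished manuscript*

## Abstract

In a topic model, each document is a short sample from its own word distribution, and these distributions are drawn from an unknown mixing measure. Most recovery guarantees impose a parametric or combinatorial structure on this measure. Li, Rabani, Schulman and Swamy (2015) showed that none is needed: every mixing measure supported on a $k$-dimensional subspace can be learned to Wasserstein error $\varepsilon$ from documents of length roughly $k^{11}/\varepsilon^{10}$. We ask how short the documents can be.

We prove that length $\Theta(k/\varepsilon)$ is necessary and sufficient, whatever the vocabulary size $n$. For documents of length $t$ above this threshold, and up to $\varepsilon^{-2k}$, the optimal number $N^*$ of documents satisfies
$$\log N^*\asymp \log n+k\log\frac1\varepsilon+\frac{k^2}{t\varepsilon^2},$$
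with absolute constants. Our algorithm adapts the noisy moment matching method that Ding, He and Zhu (2026) use for private synthetic data. The main new ingredient is a Jackson theorem with optimal dependence on the dimension for every subspace of $\ell_1$.

## 1 Introduction

Many datasets consist of a large number of units with only a few categorical observations each. Examples include the words of a document (Hofmann, 1999; Blei et al., 2003), the purchases of a customer (Kleinberg and Sandler, 2008), and the alleles of an individual (Pritchard et al., 2000). A common model gives every unit its own distribution over the categories and treats these distributions as draws from a population. The population is the object of interest, since it describes how the units differ.

Much of the algorithmic theory relies on structure in the population, such as a Dirichlet law (Anandkumar et al., 2012) or anchor words (Arora et al., 2012). Under such assumptions two or three observations per unit can suffice. Without them, the number of observations per unit limits what can be learned, even from infinitely many units. This paper determines that limit.

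### 1.1 Learning mixtures of discrete distributions

Let $\Delta_n$ be the set of probability vectors on a vocabulary $[n]$, and let $\vartheta$ be a probability measure on $\Delta_n$. A *document of length $t$* is generated by drawing $p\sim\vartheta$ and then drawing $t$ independent words from $p$. We observe $N$ independent documents and wish to estimate $\vartheta$ in the Wasserstein distance
$$W_1(\vartheta,\vartheta')=\sup_{\mathrm{Lip}(f)\le1}\int f\,d(\vartheta-\vartheta'),$$
where Lipschitz constants refer to the $\ell_1$ norm. Let $\mathcal P_{n,k}$ be the set of all $\vartheta$ whose support spans a linear subspace of dimension at most $k$. The subspace is unknown. This class contains every topic model with $k$ topics, with an arbitrary law for the topic proportions.

When $\vartheta$ has only $k$ atoms, Rabani et al. (2014) showed that length $2k-1$ is necessary and sufficient. Gordon et al. (2020) and Fan and Li (2023) gave improved algorithms for that case. Li et al. (2015) introduced the general problem over $\mathcal P_{n,k}$. They reach error $\varepsilon$ with $O(k^4n^3\log n/\varepsilon^6)$ documents of length at most two and $(k/\varepsilon)^{O(k)}$ documents of length $\widetilde O(k^{11}/\varepsilon^{10})$. To our knowledge this is still the best guarantee for the class.

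Much more is known for a vocabulary of two words, where $\vartheta$ is a population of coins. There the best possible error is of order $1/t$ (Li et al., 2015; Tian et al., 2017). With $N$ coins it is of order $1/\sqrt{t\log N}$ over a wide range of $t\gtrsim\log N$ (Vinayak et al., 2019; Musco et al., 2025). Lee and Kennedy (2026) treat smooth mixing densities. Tian et al. (2017) also allow several coins per unit, with constants that depend on the dimension in an unspecified way.

These results leave a wide gap between the lower bound $1/\varepsilon$ and the upper bound $k^{11}/\varepsilon^{10}$. A natural target inside this gap is $k/\varepsilon^2$, the length needed to estimate the distribution of a single document when the subspace is known. This leads to the following question:

> *How long must documents be for an arbitrary $k$-dimensional mixture to be learnable, and how many documents of each length are needed?*

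We show that the threshold is $k/\varepsilon$. Thus the population can be learned from documents far too short to be estimated one at a time.

### 1.2 Main results

Throughout, $2\le k\le n$, and $c,C$ denote positive absolute constants.

**Definition 1 (Sample complexity).** Let $N^*=N^*(n,k,t,\varepsilon)$ be the least $N$ for which some estimator $\widehat\vartheta$, possibly randomized, based on $N$ documents of length $t$ satisfies
$$\sup_{\vartheta\in\mathcal P_{n,k}}\mathbb E\,W_1(\vartheta,\widehat\vartheta)\le\varepsilon .$$
If there is no such $N$, set $N^*=\infty$.

Our first result is algorithmic.

**Theorem 2 (Learning from short documents).** *Let $\varepsilon\in(0,1/2]$ and $t\ge 576\,k/\varepsilon$. For every $\vartheta\in\mathcal P_{n,k}$, Algorithm 1 returns a probability measure $\widehat\vartheta$ on $\Delta_n$ with $\mathbb E\,W_1(\vartheta,\widehat\vartheta)\le\varepsilon$, using*
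$$N\le\varepsilon^{-Ck}\left(n\log(2n)+\exp\Big(\frac{Ck^2}{t\varepsilon^2}\Big)\right)$$
*documents.*

The expected running time is polynomial in $n$, $N$, $t$ and $k^k$; see Appendix F.

**Remark 3 (Comparison with Li et al., 2015).** Once $t\ge Ck/(\varepsilon^2\log(1/\varepsilon))$, Theorem 2 uses
$$n\log(2n)\,\varepsilon^{-O(k)}\le(n\log 2n)^{3/2}+\varepsilon^{-O(k)}$$
documents. This improves at once the document length, the power of $n$, and the term $(k/\varepsilon)^{O(k)}$.

The next theorem shows that the length threshold and each term in the sample size are needed.

**Theorem 4 (Minimax lower bound).** *Let $\varepsilon\le c$. If $t\le k/(192\varepsilon)$, then $N^*=\infty$. For every $t\geq1$,*
$$N^*\ge\max\left\{\varepsilon^{-k/6},\ \ c\exp\Big(\frac{ck^2}{t\varepsilon^2}\Big),\ \ \frac{cn}{t\varepsilon^2}\right\}.$$

The hard instances are ordinary topic models with at most $k$ topics. Together the two theorems give the following characterization.

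**Corollary 5.** *For $\varepsilon\le c$ and $576\,k/\varepsilon\le t\le\varepsilon^{-2k}$,*
$$\log N^*\asymp\log n+k\log\frac1\varepsilon+\frac{k^2}{t\varepsilon^2}.$$

There are therefore two transitions. Learning becomes possible at $t\asymp k/\varepsilon$, where it takes $\exp(\Theta(k/\varepsilon))$ documents for a small vocabulary. At $t\asymp k/(\varepsilon^2\log(1/\varepsilon))$ the cost falls to $\varepsilon^{-\Theta(k)}$, which is needed even if each $p$ is observed exactly.

Our bounds determine $\log N^*$ up to a constant factor. We do not determine the constants in the exponents, or whether the factor $\varepsilon^{-Ck}$ that multiplies $n$ can be made polynomial in $k/\varepsilon$.

**Technical overview.** Ding et al. (2026), building on Musco et al. (2025), bound an integral probability metric by a Jackson approximation term plus an $\ell_2$ discrepancy between moments. They then fit a measure on a grid to noisy moments by least squares. We follow this plan, with sampling noise in place of privacy noise. Their tensor-product basis is adapted to a cube. Our domain is an arbitrary section of the $\ell_1$ ball, and the dependence on its dimension is the quantity we want to find.

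We use the Fourier moments $\int e^{\mathrm i\langle a,p\rangle}d\vartheta(p)$. If $\|a\|_\infty\le m\le t/8$, one document gives a nearly unbiased estimate of this moment, of size $e^{O(m^2/t)}$. On a subspace, the available frequencies fill a zonotope $mZ$. We therefore need a smoothing kernel that has spectrum in $mZ$ and moves mass by only $O(k/m)$. Passing through the Euclidean Jackson theorem (Newman and Shapiro, 1964) gives $k^{3/2}/m$.

Following Yudin (1976), we build the kernel from a function of small Dirichlet energy. We show that every zonotope in Lewis position supports such a function, with energy of the same order as for the cube. This is a spectral analogue of a volume inequality of Ball (1991). The change of variables in its proof comes from Barthe (1998).

For Theorem 4, a dimension count yields two separated mixtures with many equal moments. Shrinking them towards the uniform distribution makes their documents hard to distinguish, as in the polynomial method (Wu and Yang, 2020; Vinayak et al., 2019). The remaining terms come from Assouad's method (Yu, 1997), with bump functions as in Ding et al. (2026).

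**Organization of the paper.** Section 2 collects preliminaries. Section 3 relates the Wasserstein distance to Fourier moments. Section 4 presents the algorithm and proves Theorem 2. Appendix A proves Theorem 4 and Corollary 5. Appendices B to E contain the deferred proofs, and Appendix F discusses running time.

## 2 Preliminaries

### 2.1 Subspaces of $\ell_1$

We write $|\cdot|$ for the Euclidean norm. For a $k$-dimensional subspace $U\subseteq\mathbb R^n$, let
$$B=\{x\in U:\|x\|_1\le1\},\qquad Z=\text{the orthogonal projection of }[-1,1]^n\text{ onto }U .$$
Then $Z$ is the polar of $B$ in $U$. For each $\xi\in mZ$ there is $a\in[-m,m]^n$ with $\langle a,x\rangle=\langle\xi,x\rangle$ for all $x\in U$. We call $a$ a *lift* of $\xi$.

By the Blaschke–Santaló inequality (Santaló, 1949), $\mathrm{vol}(B)\mathrm{vol}(Z)$ is at most the squared volume of the Euclidean unit ball of $\mathbb R^k$. Hence
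$$\mathrm{vol}(B)\,\mathrm{vol}(Z)\le(2\pi e/k)^k.\tag{1}$$

We also use the following choice of coordinates.

**Lemma 6 (Lewis position; Lewis, 1978).** *There are a linear isomorphism $T:\mathbb R^k\to U$, finitely many unit vectors $u_j\in\mathbb R^k$, and weights $c_j>0$ such that*
$$\sum_jc_ju_ju_j^\top=I_k,\qquad \|Tx\|_1=\sum_jc_j|\langle u_j,x\rangle|\quad\text{for all }x\in\mathbb R^k .$$

Taking traces gives $\sum_jc_j=k$. By the Cauchy–Schwarz inequality, $\|Tx\|_1\le\sqrt k\,|x|$.

### 2.2 Fourier moments

For a finite signed measure $\mu$ on $U$ and $m>0$, define
$$\Phi_\mu(\xi)=\int e^{\mathrm i\langle\xi,x\rangle}d\mu(x),\qquad \Gamma(\mu)^2=\frac1{\mathrm{vol}(mZ)}\int_{mZ}|\Phi_\mu(\xi)|^2\,d\xi .$$
For $a\in\mathbb R^n$ and a document $w=(w_1,\dots,w_t)$, let
$$Y_a(w)=\sum_{j=0}^t\mathrm i^{\,j}\,\frac{(t-j)!}{t!}\,E_j(a_{w_1},\dots,a_{w_t}),$$
where $E_j$ is the $j$-th elementary symmetric polynomial. This is the U-statistic for a Taylor polynomial of the exponential. The next lemma is proved in Appendix B.

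**Lemma 7 (A Fourier moment from one document).** *Suppose $\|a\|_\infty\le m\le t/8$, and let the words of $w$ be drawn independently from $p\in\Delta_n$. Then*
$$\big|\mathbb E\,Y_a(w)-e^{\mathrm i\langle a,p\rangle}\big|\le e^{-t},\qquad |Y_a(w)|\le2e^{8m^2/t}.$$

## 3 Wasserstein distance and Fourier moments

The results of this section hold for every $k\geq1$. We begin with the Jackson theorem, which is proved in Appendix C.

**Theorem 8 (Jackson kernel for subspaces of $\ell_1$).** *For every $k$-dimensional subspace $U\subseteq\mathbb R^n$ and every $m>0$, there is a probability measure $\kappa$ on $U$, with a density, such that*
$$\Phi_\kappa(\xi)=0\ \text{ for }\xi\notin mZ,\qquad\int\|x\|_1\,d\kappa(x)\le\frac{5k}m .$$

Convolving with $\kappa$ changes a $1$-Lipschitz function by at most $5k/m$ and removes all frequencies outside $mZ$. This yields our counterpart of the moment inequality of Ding et al. (2026). The proof is in Appendix D.

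**Theorem 9 ($W_1$-distance from Fourier moments).** *For probability measures $\mu,\mu'$ on $2B$ and every $m>0$,*
$$W_1(\mu,\mu')\le\frac{10k}m+2\Big(\frac{4em}k\Big)^{k/2}\,\Gamma(\mu-\mu').$$

As a consequence, we find how much documents of length $t$ reveal when their number is unlimited. This is also proved in Appendix D.

**Corollary 10.** *If $\vartheta,\vartheta'\in\mathcal P_{n,k}$ induce the same law on documents of length $t$, then $W_1(\vartheta,\vartheta')\le164\,k/t$. For $2\le k\le n$, some such pair has $W_1(\vartheta,\vartheta')\ge\frac1{48}\min\{1,k/t\}$.*

## 4 Moment matching for short documents

Algorithm 1 estimates the subspace, estimates Fourier moments on it, and fits a measure to these moments. We choose the frequencies at random, as in Rahimi and Recht (2007), and we also choose the grid at random. A small random shift in Step 3 smooths the target, so that a grid of size $\varepsilon^{-O(k)}$ is enough.

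The first step is a spectral method on normalized word pairs, in the spirit of Rabani et al. (2014), Li et al. (2015) and Huang et al. (2018). The procedure and its proof are in Appendix E.

**Lemma 11 (Subspace estimation).** *There is an absolute constant $C_0$ with the following property. Let $\vartheta\in\mathcal P_{n,k}$, $\beta\in(0,1)$ and $N_0\ge C_0k^2\beta^{-4}n\log(2n)$. From the first two words of $2N_0$ documents one can compute a $k$-dimensional subspace $U$ and a continuous map $P:\Delta_n\to B$ such that*
$$\mathbb E\int\|p-P(p)\|_1\,d\vartheta(p)\le\beta .$$

---

**Algorithm 1: Fourier moment matching for short documents**

**Input:** documents of length $t$ over $[n]$, dimension $k$, accuracy $\varepsilon$.

Set $\alpha=\varepsilon/72$, $m=k/\alpha$, $\tau=\alpha\,(\alpha/(4e))^{k/2}$, and
$$G=\big\lceil4(2/\alpha)^k\tau^{-2}\big\rceil,\qquad R=\big\lceil2\tau^{-4}\log(2G^2)\big\rceil,\qquad N_1=\big\lceil4\tau^{-2}e^{16m^2/t}\big\rceil .$$

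1. Compute $U$ by Lemma 11 with $\beta=\tau/m$ and the least admissible $N_0$. Let $B$ and $Z$ be as in Section 2.1.

2. Independently draw $g_1,\dots,g_G$ uniformly from $2B$ and $\xi_1,\dots,\xi_R$ uniformly from $mZ$. Compute a lift $a_r$ of each $\xi_r$.

3. Take $N_1$ new documents $w^{(l)}$ and independent uniform points $v_l\in\alpha B$. For $r\in[R]$, set
$$\widehat y_r=\frac1{N_1}\sum_{l=1}^{N_1}Y_{a_r}(w^{(l)})\,e^{\mathrm i\langle a_r,v_l\rangle}.$$

4. Among probability measures $q=\sum_jq_j\delta_{g_j}$, find one that minimizes
$$\frac1R\sum_{r=1}^R|\widehat y_r-\Phi_q(\xi_r)|^2$$
up to additive error $\tau^2$.

5. For each $j$, find a point $\bar g_j\in\Delta_n$ closest to $g_j$ in $\ell_1$.

**Output:** $\widehat\vartheta=\sum_jq_j\delta_{\bar g_j}$.

---

We now bound the sample size and the error, which proves Theorem 2.

### 4.1 Sample size

Since $\varepsilon\le1/2$ and $k\le2^k$, each of $m$, $1/\tau$, $G$ and $R$ is at most $\varepsilon^{-Ck}$. Hence
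$$N_0\le\varepsilon^{-Ck}n\log(2n),\qquad N_1\le\varepsilon^{-Ck}\exp\big(Ck^2/(t\varepsilon^2)\big).$$
The algorithm uses $2N_0+N_1$ documents, as claimed.

The hypothesis on $t$ says that $t\ge8m$, so Lemma 7 applies. Also
$$\log(1/\tau)=\log(1/\alpha)+\tfrac k2\log(4e/\alpha)\le3k/\alpha\le t,$$
so $e^{-t}\le\tau$.

### 4.2 Accuracy

For $y\in\mathbb C^R$ write $\|y\|_R^2=\frac1R\sum_r|y_r|^2$. We identify $\Phi_\mu$ with the vector $(\Phi_\mu(\xi_r))_{r\le R}$ inside this norm.

**(1) Error in Step 1.** Let $\eta=\int\|p-P(p)\|_1\,d\vartheta(p)$. By Lemma 11, $\mathbb E\eta\le\tau/m\le\alpha$. Let $\nu$ be the law of $P(p)+v$, where $p\sim\vartheta$ and $v$ is independent and uniform on $\alpha B$. Then
$$\mathbb E\,W_1(\vartheta,\nu)\le\mathbb E\eta+\alpha\le2\alpha.\tag{2}$$
The measure $\nu$ is supported on $2B$. Its density $h$ with respect to the uniform distribution on $2B$ is at most $(2/\alpha)^k$.

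**(2) Error in Step 2.** Condition on Step 1, and let $\nu'=\frac1G\sum_jh(g_j)\delta_{g_j}$. For each fixed $\xi$, the variable $\Phi_{\nu'}(\xi)$ has mean $\Phi_\nu(\xi)$ and variance at most $(2/\alpha)^k/G\le\tau^2/4$.

Let $q^*$ be $\nu'$ normalized to mass one, or $\delta_{g_1}$ if $\nu'=0$. Then $|\Phi_{q^*}(\xi)-\Phi_{\nu'}(\xi)|\le|\Phi_{\nu'}(0)-1|$. Using the variance bound at $\xi$ and at $0$ gives $\mathbb E|\Phi_{q^*}(\xi)-\Phi_\nu(\xi)|^2\le\tau^2$. The frequencies are independent of the grid, so
$$\mathbb E\,\Gamma(q^*-\nu)\le\tau,\qquad\mathbb E\,\|\Phi_{q^*}-\Phi_\nu\|_R\le\tau.\tag{3}$$

Next, for $\xi$ uniform on $mZ$, let
$$\zeta=\max_{j,j'}\Big|\mathbb E_\xi\cos\langle\xi,g_j-g_{j'}\rangle-\frac1R\sum_r\cos\langle\xi_r,g_j-g_{j'}\rangle\Big| .$$
Hoeffding's maximal inequality gives $\mathbb E\zeta\le\sqrt{2\log(2G^2)/R}\le\tau^2$. If $\sigma$ is a difference of two probability measures on the grid, its total variation norm is at most $2$. Expanding $|\Phi_\sigma|^2$ therefore shows that, for all such $\sigma$ simultaneously,
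$$\Gamma(\sigma)^2\le\|\Phi_\sigma\|_R^2+4\zeta.\tag{4}$$

**(3) Error in Step 3.** Condition on Steps 1 and 2. Since $P(p)+v\in U$, we have
$$\Phi_\nu(\xi_r)=\mathbb E\,e^{\mathrm i\langle a_r,P(p)\rangle}\cdot\mathbb E\,e^{\mathrm i\langle a_r,v\rangle}.$$
Moreover, $|\langle a_r,p-P(p)\rangle|\le m\|p-P(p)\|_1$. By Lemma 7, $\widehat y_r$ estimates $\Phi_\nu(\xi_r)$ with bias at most $e^{-t}+m\eta$ and variance at most $4e^{16m^2/t}/N_1\le\tau^2$. Averaging over $r$ and then removing the conditioning gives
$$\mathbb E\,\|\widehat y-\Phi_\nu\|_R\le e^{-t}+m\,\mathbb E\eta+\tau\le3\tau.\tag{5}$$

**(4) Error in Step 4.** The measure $q^*$ is feasible, so $\|\widehat y-\Phi_q\|_R\le\|\widehat y-\Phi_{q^*}\|_R+\tau$. By (3) and (5),
$$\mathbb E\,\|\Phi_q-\Phi_{q^*}\|_R\le2\,\mathbb E\,\|\widehat y-\Phi_{q^*}\|_R+\tau\le9\tau .$$
By (4), $\mathbb E\,\Gamma(q-q^*)\le9\tau+2\sqrt{\mathbb E\zeta}\le11\tau$. With (3), this gives $\mathbb E\,\Gamma(q-\nu)\le12\tau$. Theorem 9 now yields
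$$\mathbb E\,W_1(q,\nu)\le10\alpha+2(4e/\alpha)^{k/2}\cdot12\tau=34\alpha.\tag{6}$$

**(5) Total error.** For every $p\in\Delta_n$,
$$\|\bar g_j-p\|_1\le\|\bar g_j-g_j\|_1+\|g_j-p\|_1\le2\|g_j-p\|_1 .$$
Applying this to an optimal coupling gives $W_1(\vartheta,\widehat\vartheta)\le2W_1(\vartheta,q)$. By (2) and (6),
$$\mathbb E\,W_1(\vartheta,\widehat\vartheta)\le2(2\alpha+34\alpha)=\varepsilon.\qquad\blacksquare$$

## Appendix A. Minimax lower bound

### A.1 Construction of word distributions

Let $d=\lfloor k/2\rfloor$, so that $d\ge k/3$. For $x\in[-1,1]^d$, define $p_x\in\Delta_n$ by
$$p_x(2j-1)=\frac{1+x_j}{2d},\qquad p_x(2j)=\frac{1-x_j}{2d}\qquad(j\in[d]),$$
with all other entries zero. Then $\|p_x-p_y\|_1=\|x-y\|_1/d$. These vectors use at most $k$ words, so every measure on them lies in $\mathcal P_{n,k}$.

**Lemma 12 (Packing).** *For every $\lambda>0$ there is a finite set $S\subseteq[-1,1]^d$ with $|S|\ge(e\lambda)^{-d}$ and $\|p_x-p_y\|_1\ge\lambda$ for all distinct $x,y\in S$.*

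*Proof.* Take a maximal set with this separation. The $\ell_1$ balls of radius $\lambda d$ around its points cover the cube. Each has volume $(2\lambda d)^d/d!\le(2e\lambda)^d$. ∎

### A.2 Total variation distance bound

Write $Q_\vartheta$ for the law of one document under $\vartheta$.

**Lemma 13 (Two mixtures with equal moments).** *For every integer $L\ge0$ and every $s\in(0,1]$, there are $\vartheta_+,\vartheta_-\in\mathcal P_{n,k}$ with*
$$W_1(\vartheta_+,\vartheta_-)\ge\frac{sd}{8(L+d)},\qquad\mathrm{TV}(Q_{\vartheta_+},Q_{\vartheta_-})^2\le\sum_{j=L+1}^{t}\binom tjs^{2j}.$$

*Proof.* Apply Lemma 12 with $\lambda=d/(8(L+d))$. Since $8>e^2$,
$$|S|>\Big(\frac{e(L+d)}d\Big)^d\ge\binom{L+d}d .$$
The right side is the dimension of the space of polynomials of degree at most $L$ in $d$ variables. Hence some nonzero signed measure on $S$ annihilates all these polynomials. Its total mass is zero, so after scaling it equals $\mu_+-\mu_-$ for probability measures $\mu_\pm$ with disjoint supports.

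Let $\vartheta_\pm$ be the law of $p_{sx}$ for $x\sim\mu_\pm$. The two supports are at distance at least $s\lambda$, which proves the first claim.

Let $\ell_x$ be the density of $p_{sx}^{\otimes t}$ with respect to $p_0^{\otimes t}$. In $L^2(p_0^{\otimes t})$, a direct computation gives $\langle\ell_x,\ell_y\rangle=(1+s^2\langle x,y\rangle/d)^t$. With $\mu=\mu_+-\mu_-$,
$$4\,\mathrm{TV}(Q_{\vartheta_+},Q_{\vartheta_-})^2\le\Big\|\int\ell_x\,d\mu(x)\Big\|_{L^2}^2=\sum_{j=0}^t\binom tjs^{2j}\iint\Big(\frac{\langle x,y\rangle}d\Big)^jd\mu(x)\,d\mu(y).$$
The double integral vanishes for $j\le L$ and is at most $4$ for every $j$. ∎

### A.3 Assouad-type bounds

**Lemma 14.** *For $\varepsilon\le c$ and every $t$, we have $N^*\ge\varepsilon^{-k/6}$ and $N^*\ge n/(288\,t\varepsilon^2)$.*

*Proof.* Apply Lemma 12 with $\lambda=8\varepsilon$. Arrange the vectors $p_x$, $x\in S$, into $M=\lfloor|S|/2\rfloor$ disjoint pairs $(z_j^+,z_j^-)$. For a uniformly random $\sigma\in\{\pm\}^M$, let $\vartheta_\sigma$ be uniform on $\{z_j^{\sigma_j}:j\in[M]\}$. Define
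$$f_j(p)=(\lambda/2-\|p-z_j^+\|_1)_+-(\lambda/2-\|p-z_j^-\|_1)_+ .$$
The centers are $\lambda$-separated, so every signed sum $\sum_j\pm f_j$ is $1$-Lipschitz. Therefore
$$W_1(\vartheta_\sigma,\widehat\vartheta)\ge\sum_{j=1}^M\Big|\frac{\sigma_j\lambda}{2M}-\int f_j\,d\widehat\vartheta\Big| .$$

With probability at least $1-N/M$, no document is generated from the $j$-th pair. On this event $\sigma_j$ is independent of $\widehat\vartheta$, so the $j$-th term has conditional expectation at least $\lambda/(2M)$. The average risk is thus at least $4\varepsilon(1-N/M)$. It follows that
$$N^*>M/2\ge(8e\varepsilon)^{-d}/6\ge\varepsilon^{-d/2}\geq\varepsilon^{-k/6}$$
for $\varepsilon\le(48e)^{-2}$.

For the second bound, define $p_x$ as before but with $d'=\lfloor n/2\rfloor$ in place of $d$. Let $\vartheta$ be the point mass at $p_{s\sigma}$, where $s=4\varepsilon\le1/2$ and $\sigma\in\{\pm1\}^{d'}$. The data are then $Nt$ independent words. The mean $\widehat p$ of $\widehat\vartheta$ satisfies $\|\widehat p-p_{s\sigma}\|_1\le W_1(\vartheta,\widehat\vartheta)$.

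Flipping $\sigma_j$ changes only the $j$-th pair of entries, by $2s/d'$ in $\ell_1$. The resulting Kullback–Leibler divergence per word is $\frac s{d'}\log\frac{1+s}{1-s}\le3s^2/d'$. If $Nt\le d'/(96\varepsilon^2)$, Pinsker's inequality bounds the total variation distance between the two samples by $1/2$. Each pair then contributes at least $s/(2d')$ to the average risk, for a total of $2\varepsilon$. Since $d'\ge n/3$, the claim follows. ∎

### A.4 Proof of Theorem 4

Suppose $W_1(\vartheta_+,\vartheta_-)\ge4\varepsilon$. By the triangle inequality, every estimator has risk at least $2\varepsilon\,(1-N\,\mathrm{TV}(Q_{\vartheta_+},Q_{\vartheta_-}))$ under one of the two mixtures. Hence
$$N^*\ge\frac1{2\,\mathrm{TV}(Q_{\vartheta_+},Q_{\vartheta_-})}.\tag{7}$$

**Step 1: Short documents.** Suppose $t\le d/(64\varepsilon)$ and $\varepsilon\le1/64$. Lemma 13 with $L=t$ and $s=1$ gives two mixtures at distance at least $4\varepsilon$ with the same document law. So $N^*=\infty$. This covers all $t\le k/(192\varepsilon)$.

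**Step 2: Longer documents.** Suppose $t>d/(64\varepsilon)$, and set
$$L=\Big\lfloor\frac{d^2}{2^{16}t\varepsilon^2}\Big\rfloor,\qquad s=\frac{64\varepsilon L}d .$$
If $L<d$, then $k^2/(t\varepsilon^2)\le Ck$. In that case the exponential bound follows from $N^*\ge\varepsilon^{-k/6}$.

Now assume $L\ge d$. The bound on $t$ gives $s\le1/16$, and the definition of $L$ gives $ts^2\le L/16$. The mixtures of Lemma 13 are at distance at least $sd/(16L)=4\varepsilon$. For $j>L$,
$$\binom tjs^{2j}\le\Big(\frac{ets^2}j\Big)^j\le4^{-j}.$$
So the total variation distance is at most $2^{-L}$. By (7), $N^*\ge2^{L-1}\ge c\exp(ck^2/(t\varepsilon^2))$.

Lemma 14 supplies the other two terms. ∎

*Proof of Corollary 5.* The upper bound follows from Theorem 2. By Theorem 4, $\log N^*\ge\frac k6\log(1/\varepsilon)$. Next, $k^2/(t\varepsilon^2)\le C(\log N^*+1)$. Finally, since $t\le\varepsilon^{-2k}$,
$$\log n\le\log N^*+2k\log(1/\varepsilon)+C .$$
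Each of the three terms is therefore $O(\log N^*)$. ∎

## Appendix B. Proof of Lemma 7

Let $s=\langle a,p\rangle$, so that $|s|\le m$. By independence, $\mathbb E\,E_j(a_{w_1},\dots,a_{w_t})=\binom tjs^j$. Thus $\mathbb E\,Y_a(w)=\sum_{j\le t}(\mathrm is)^j/j!$. This differs from $e^{\mathrm is}$ by at most
$$\frac{m^{t+1}}{(t+1)!}\le\Big(\frac e8\Big)^{t+1}\le e^{-t}.$$

For the second claim, use $\int_0^\infty z^{t-j}e^{-z}dz=(t-j)!$ to write
$$Y_a(w)=\frac1{t!}\int_0^\infty\prod_{l=1}^t(z+\mathrm i\,a_{w_l})\,e^{-z}\,dz .$$
The product has modulus at most $(z^2+m^2)^{t/2}$. For $z\ge t/4$, this is at most $z^te^{tm^2/(2z^2)}\le z^te^{8m^2/t}$. For $z<t/4$, it is at most $(\sqrt5\,t/8)^t\le(t/e)^t\le t!$. Hence $|Y_a(w)|\le e^{8m^2/t}+1\le2e^{8m^2/t}$. ∎

## Appendix C. Jackson's theorem for subspaces of $\ell_1$

We work in the coordinates of Lemma 6. The norm becomes $\|x\|=\sum_jc_j|\langle u_j,x\rangle|$, and the polar of its unit ball is
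$$Z_0=T^*Z=\Big\{\sum_jc_j\theta_ju_j:\ |\theta_j|\le1\Big\}.$$

**Lemma 15 (Dirichlet energy on a zonotope).** *There is a real Lipschitz function $\varphi$ on $\mathbb R^k$, supported in $\frac\pi2Z_0$, with $\int\varphi^2=1$ and $\int|\nabla\varphi|^2\le2k$.*

*Proof.* Let $\psi(s)=s\arctan s-\frac12\log(1+s^2)$, so that $\psi'=\arctan$. For $y\in\mathbb R^k$, write $s_j=\langle u_j,y\rangle$ and $F(y)=\sum_jc_j\psi(s_j)$. Then
$$\nabla F(y)=\sum_jc_j\arctan(s_j)\,u_j,\qquad H(y):=\nabla^2F(y)=\sum_j\frac{c_j}{1+s_j^2}\,u_ju_j^\top\succ0 .$$
So $\nabla F$ is a diffeomorphism of $\mathbb R^k$ onto an open set $\Omega\subseteq\frac\pi2Z_0$.

Let $V$ be the Legendre transform of $F$ on $\Omega$. At the point $\xi=\nabla F(y)$,
$$V(\xi)=\langle y,\xi\rangle-F(y)=\frac12\sum_jc_j\log(1+s_j^2),\qquad\nabla V(\xi)=y,\qquad\nabla^2V(\xi)=H(y)^{-1}.$$
In particular $V\ge0$. Since $\sum_jc_js_j^2=|y|^2$, the value of $V$ tends to infinity as $|y|\to\infty$. So the sublevel sets of $V$ are compact subsets of $\Omega$.

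We next bound the Laplacian of $V$. Fix $v\in\mathbb R^k$ and let $z=H^{-1}v$. By Lemma 6 and the Cauchy–Schwarz inequality,
$$\langle v,z\rangle=\sum_jc_j\langle u_j,v\rangle\langle u_j,z\rangle\le\Big(\sum_jc_j(1+s_j^2)\langle u_j,v\rangle^2\Big)^{1/2}\langle z,Hz\rangle^{1/2}.$$
Since $\langle z,Hz\rangle=\langle v,z\rangle=\langle v,H^{-1}v\rangle$, this shows that $H^{-1}\preceq\sum_jc_j(1+s_j^2)u_ju_j^\top$. Taking traces,
$$\Delta V\le\sum_jc_j(1+s_j^2)=k+|y|^2=k+|\nabla V|^2 .$$
The function $h=e^{-V}$ therefore satisfies
$$-\Delta h=(\Delta V-|\nabla V|^2)\,h\le kh\qquad\text{on }\Omega .$$

For $\theta\in(0,1)$, let $\varphi_\theta=(h-\theta)_+$, extended by zero outside $\Omega$. It is Lipschitz and has compact support in $\Omega$. Integration by parts gives
$$\int|\nabla\varphi_\theta|^2=\int_\Omega\langle\nabla\varphi_\theta,\nabla h\rangle=-\int_\Omega\varphi_\theta\,\Delta h\le k\int_\Omega h^2 .$$
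The last integral is finite, because $h\le1$ and $\Omega$ is bounded. As $\theta\to0$, we have $\int\varphi_\theta^2\to\int_\Omega h^2$. Choose $\theta$ with $\int\varphi_\theta^2\ge\frac12\int_\Omega h^2$, and normalize. ∎

*Proof of Theorem 8.* Let $\varphi$ be as in Lemma 15, and let $\widehat\varphi(x)=\int\varphi(\xi)e^{-\mathrm i\langle\xi,x\rangle}d\xi$. By Plancherel's theorem, $(2\pi)^{-k}|\widehat\varphi|^2$ is the density of a random vector $X$ with
$$\mathbb E|X|^2=\int|\nabla\varphi|^2\le2k .$$
Hence $\mathbb E\|X\|\le\sqrt k\,\mathbb E|X|\le\sqrt2\,k$. The characteristic function of $X$ is $\xi\mapsto\int\varphi(\omega+\xi)\varphi(\omega)\,d\omega$, which vanishes outside $\pi Z_0$.

Let $\kappa$ be the law of $\frac\pi mTX$. Then $\Phi_\kappa(\xi)=0$ unless $T^*\xi\in mZ_0$, that is, unless $\xi\in mZ$. Moreover, $\int\|x\|_1\,d\kappa\le\sqrt2\,\pi k/m\le5k/m$. ∎

## Appendix D. Proofs of Theorem 9 and Corollary 10

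*Proof of Theorem 9.* Let $f$ be $1$-Lipschitz on $U$. We may assume $f(0)=0$. Put $b(x)=(4-\|x\|_1)_+$ and replace $f$ by $\max\{-b,\min\{f,b\}\}$. This does not change $f$ on $2B$. The new function is $1$-Lipschitz, is bounded by $2$, and vanishes outside $4B$.

Let $\kappa$ be the kernel of Theorem 8, and let $g$ be the density of $(\mu-\mu')*\kappa$. Then
$$\int f\,d(\mu-\mu')\le\frac{10k}m+\int fg\le\frac{10k}m+\|f\|_{L^2}\|g\|_{L^2}.$$
We have $\|f\|_{L^2}^2\le4\,\mathrm{vol}(4B)$. The Fourier transform of $g$ is $\Phi_{\mu-\mu'}\Phi_\kappa$, and $|\Phi_\kappa|\le\mathbf 1_{mZ}$. By Plancherel's theorem,
$$\|g\|_{L^2}^2\le(2\pi)^{-k}\,\mathrm{vol}(mZ)\,\Gamma(\mu-\mu')^2 .$$
Using (1),
$$\|f\|_{L^2}^2\|g\|_{L^2}^2\le4\Big(\frac{4m}{2\pi}\Big)^k\Big(\frac{2\pi e}k\Big)^k\Gamma(\mu-\mu')^2=4\Big(\frac{4em}k\Big)^k\Gamma(\mu-\mu')^2 .$$
Taking the supremum over $f$ completes the proof. ∎

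*Proof of Corollary 10.* Let $U$ be the span of the two supports, of dimension $r\le2k$, and take $m=t/8$. Every statistic $Y_a$ has the same mean under both mixtures. By Lemma 7, $|\Phi_{\vartheta-\vartheta'}|\le2e^{-t}$ on $mZ$. Theorem 9 and the inequality $ex\le e^x$ give
$$W_1(\vartheta,\vartheta')\le\frac{80r}t+4\Big(\frac{et}{2r}\Big)^{r/2}e^{-t}\le\frac{80r}t+4e^{-3t/4}\le\frac{82r}t\le\frac{164k}t .$$
The second claim follows from Lemma 13 with $L=t$ and $s=1$. ∎

## Appendix E. Proof of Lemma 11

**The procedure.** Let $\widehat f\in\Delta_n$ be the empirical distribution of the first words of $N_0$ documents. Set $\rho_i=\widehat f_i+1/n$ and $D=\mathrm{diag}(\rho)$, so that $\mathrm{tr}\,D=2$.

For each of the other $N_0$ documents, form
$$A=\frac{\mathbf e_{w_1}\mathbf e_{w_2}^\top}{\sqrt{\rho_{w_1}\rho_{w_2}}},\qquad X=\frac{A+A^\top}2 .$$
Let $\widehat S$ be the average of these matrices $X$. Let $\Pi$ be the orthogonal projection onto eigenvectors of its $k$ largest eigenvalues. Define
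$$U=D^{1/2}\,\mathrm{range}(\Pi),\qquad x(p)=D^{1/2}\Pi D^{-1/2}p,\qquad P(p)=\frac{x(p)}{\max\{1,\|x(p)\|_1\}} .$$

**The weights.** Let $\bar p=\int p\,d\vartheta$, and let $\mathcal E$ be the event that $\rho_i\ge\bar p_i/2$ for all $i$. This inequality is automatic when $\bar p_i\le2/n$. For the other words, the Chernoff bound gives
$$\mathbb P(\mathcal E^c)\le ne^{-N_0/(4n)}\le\beta/4$$
if $C_0$ is large. Since $\|p-P(p)\|_1\le2$, the event $\mathcal E^c$ contributes at most $\beta/2$ to the expected error.

**The matrix.** Condition on weights $\rho$ for which $\mathcal E$ holds. Then
$$S:=\mathbb EX=\int D^{-1/2}pp^\top D^{-1/2}\,d\vartheta(p)$$
is positive semidefinite and has rank at most $k$.

We have $\|X\|\le n$ and $X^2\preceq(AA^\top+A^\top A)/2$. Both $\mathbb E\,AA^\top$ and $\mathbb E\,A^\top A$ are diagonal, with $i$-th entry at most $n\bar p_i/\rho_i\le2n$. So $\|\mathbb EX^2\|\le2n$.

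The matrix Bernstein inequality (Tropp, 2015, Theorem 6.1.1) states that a sum $\Sigma$ of independent centered symmetric $n\times n$ matrices, each of norm at most $b$, satisfies
$$\mathbb E\|\Sigma\|\le\sqrt{2\|\mathbb E\Sigma^2\|\log(2n)}+\tfrac13b\log(2n).$$
Apply it to $\Sigma=\widehat S-S$, with $b=2n/N_0$. For $\delta=\|\widehat S-S\|$ we obtain
$$\mathbb E\delta\le3\sqrt{n\log(2n)/N_0}.$$

**The subspace.** By Weyl's inequality, all eigenvalues of $\widehat S$ after the $k$-th are at most $\delta$. Hence $(I-\Pi)S(I-\Pi)\preceq2\delta I$. This matrix has rank at most $k$, so
$$\int\big|(I-\Pi)D^{-1/2}p\big|^2\,d\vartheta(p)=\mathrm{tr}\big((I-\Pi)S(I-\Pi)\big)\le2k\delta .$$
By the Cauchy–Schwarz inequality, $\|p-x(p)\|_1\le\sqrt2\,|(I-\Pi)D^{-1/2}p|$. Also,
$$\|x(p)-P(p)\|_1=(\|x(p)\|_1-1)_+\le\|p-x(p)\|_1 .$$
Therefore $\int\|p-P(p)\|_1\,d\vartheta\le4\sqrt{k\delta}$. The conditional expectation of this bound is at most $4\sqrt{3k}\,(n\log(2n)/N_0)^{1/4}$, which is at most $\beta/2$ if $C_0$ is large. Adding the contribution of $\mathcal E^c$ proves the lemma. ∎

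## Appendix F. Computational complexity of Algorithm 1

We work with real arithmetic and treat eigendecomposition and linear programming as polynomial-time operations. We do not track bit complexity. The kernel of Theorem 8 enters only the analysis and is never computed.

Step 1 is one eigendecomposition of an $n\times n$ matrix. For Steps 2 and 3, one can compute in polynomial time an ellipsoid $\mathcal K$ with $\mathcal K\subseteq B\subseteq k^{O(1)}\mathcal K$ (Grötschel et al., 1988). Its polar approximates $Z$ within the same factor. Rejection sampling then produces a uniform point of $B$ or $Z$ after $k^{O(k)}$ trials in expectation. Testing membership in $Z$, computing a lift, and projecting onto $\Delta_n$ in Step 5 are linear programs. Each value $Y_a(w)$ takes $O(t^2)$ operations.

Step 4 minimizes a convex quadratic with bounded curvature over a simplex. The Frank–Wolfe method reaches error $\tau^2$ in $O(\tau^{-2})$ iterations (Jaggi, 2013), each of cost $O(GR)$. Since $G$, $R$ and $1/\tau$ are polynomial in $N$, the expected running time is polynomial in $n$, $N$, $t$ and $k^k$.
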